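\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ide}{id}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\act}{\triangleright}
\newcommand{\cR}{\mathcal R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\II}{\mathrm{II}_1}

\begin{document}

\title{Cocycle actions of amenable discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

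\begin{abstract}
We solve the vanishing $2$-cohomology problem for amenable discrete quantum groups. We prove that every cocycle action of such a quantum group, on a von Neumann algebra with no finite type~I summand, can be perturbed to an action. The cocycle action need not be free, the algebra need not be a factor and the quantum group need not be of Kac type. As a consequence, every minimal action of a second countable compact group on an arbitrary $\II$ factor is a dual action.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A cleft extension is the same thing as a crossed product twisted by a cocycle. This is true for Hopf algebras \cite{DT,BM}, and also for quantum groups acting on von Neumann algebras \cite{VV}. The vanishing cohomology problem asks when the cocycle can be removed or, equivalently, when the cleaving map can be chosen to be multiplicative. Over a properly infinite algebra this is always possible, and over a matrix algebra it fails already for $\mathbb Z^2$. So the problem concerns the algebras of type $\II$. There the answer depends on the group: Connes and Jones \cite{CJ} found cocycles that cannot be removed, for infinite groups with property~(T).

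For finite groups the problem was solved by Jones and Sutherland \cite{J,Su}. Ocneanu \cite{O} treated the centrally free cocycle actions of amenable groups on McDuff factors. Popa \cite{P} proved that all free cocycle actions of countable amenable groups on $\II$ factors can be untwisted, and this was extended to free cocycle actions of amenable groupoids in \cite{PSV}. A recent result for centrally free cocycle actions of groups with a compact open subgroup is \cite[Theorem~3.8]{N}. On the quantum side, Masuda \cite[Theorem~5.6]{M} dealt with the duals of finite groups. Masuda and Tomatsu \cite{MT} obtained a vanishing theorem for amenable discrete Kac algebras acting on McDuff $\II$ factors. They deduced that the minimal actions of the dual compact Kac algebras on the hyperfinite $\II$ factor are dual \cite[Corollary~7.4]{MT}.

These works leave open whether amenability alone is enough. In this paper we show that it is: \emph{if $\Gamma$ is a countable amenable discrete quantum group and $N$ is a von Neumann algebra with no finite type~I summand, then the cocycle of every cocycle action of $\Gamma$ on $N$ is a coboundary} (Theorem~\ref{main}). The condition on $N$ cannot be weakened (Remark~\ref{sharp}). We do not address the question, raised in \cite{P}, of which non amenable groups have vanishing cohomology.

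Popa's method is to find an invariant hyperfinite subfactor, and \cite[Theorem~2.12]{P} provides one for the outer actions of amenable $C^*$-tensor categories. Together with \cite{MT}, this offers another route to the case of free cocycle actions of Kac algebras on factors. But that reduction requires a factor. Moreover, outside the Kac case we know of no earlier vanishing theorem, even on the hyperfinite $\II$ factor.

Our proof uses no subfactors, central sequences or Rohlin towers. Three of its ingredients are known. The cocycle becomes trivial after tensoring with $B(\ell^2(\Gamma))$ \cite{Su,VV}; a matrix algebra can be split off from a cocycle action \cite{J,Su,M}; and F{\o}lner sets produce approximate trivializations \cite{O,MT}. The difficulty is to make these approximations converge. For this we use an exchange property (Proposition~\ref{exchange}), which we believe to be new. It reduces the comparison of two approximations to a question in which the cocycle does not appear, and that question is answered by Connes' theorem on injective von Neumann algebras \cite{C}.

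The contents are distributed in the following way. Section~\ref{prel} fixes the notation and gathers what we need about finite von Neumann algebras, discrete quantum groups and amenability. Section~\ref{cocycles} is devoted to cocycle actions and their regular trivialization. In Section~\ref{comparison} we compare the compressions of this trivialization to different F{\o}lner sets. In Section~\ref{vanishing} we prove the vanishing theorem. Section~\ref{cleft} applies it to cleft extensions and to minimal actions.

\section{Preliminaries}\label{prel}

The symbol $\ot$ stands for the tensor product of Hilbert spaces or of von Neumann algebras. We write $M_m$ for the algebra of complex $m\times m$ matrices, $\cR$ for the hyperfinite $\II$ factor and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. Tensor factors equal to $1$ or to an identity map are usually omitted.

\subsection{Finite von Neumann algebras}

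Let $B$ be a finite von Neumann algebra with center valued trace $T$. Two projections of $B$ are unitarily conjugate if and only if $T$ takes the same value on them. For $x\in B$ we set
$$
\|x\|_2\coloneqq \|T(x^*x)\|^{1/2}=\sup_{\tau}\tau(x^*x)^{1/2},
$$
where $\tau$ runs over the normal tracial states. This norm satisfies $\|x^*\|_2=\|x\|_2$ and $\|yxz\|_2\le \|y\|\,\|x\|_2\,\|z\|$. It does not change if $B$ is tensored with a finite factor. A bounded sequence that is Cauchy for $\|\cdot\|_2$ converges in the $\sigma$-strong$^*$ topology.

Let $E$ and $E'$ be Hilbert spaces with $\dim E<\infty$, let $t\in B(E',E)$ and let $x\in B(E,E')\ot B$ be a contraction. Since $txx^*t^*\le tt^*$, in $B(E)\ot B$ we have
\begin{equation}\label{HS}
\|tx\|_2\le (\dim E)^{-1/2}\,\|t\|_{\HS}.
\end{equation}

The next result is a standard consequence of \cite{C}. We fix a free ultrafilter $\omega$ on $\mathbb N$.

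\begin{proposition}\label{Connes}
Let $C$ be a separable unital nuclear $C^*$-algebra and let $\phi\colon C\to\cR^{\omega}$ be a unital $*$-homomorphism. There are unital $*$-homomorphisms $\psi_n\colon C\to \cR$ such that $(\psi_n(c))_n$ represents $\phi(c)$, for all $c\in C$.
\end{proposition}

\begin{proof}
The algebra $\phi(C)''$ is injective and has separable predual. By Connes' theorem it is hyperfinite. Hence it has a trace preserving embedding $\psi$ into $\cR$, and all its trace preserving embeddings into $\cR^\omega$ are unitarily conjugate. Let $(x_n)_n$ be a sequence of unitaries of $\cR$ that conjugates $\psi$ to the inclusion, and take $\psi_n\coloneqq\Ad x_n\circ\psi\circ\phi$.
\end{proof}

\subsection{Discrete quantum groups}

From now on $\Gamma$ is a countable discrete quantum group. Thus we have a von Neumann algebra $A=\ell^\infty(\Gamma)=\prod_{\pi\in I}M_{d_\pi}$, with $I$ countable, a comultiplication $\Delta\colon A\to A\ot A$ and a counit $\epsilon$. For each $\pi\in I$ there are $\bar\pi\in I$ and a vector $t_\pi\in\CC^{d_\pi}\ot\CC^{d_{\bar\pi}}$, of tensor rank $d_\pi=d_{\bar\pi}$, such that $\Delta(x)t_\pi=\epsilon(x)t_\pi$ for all $x\in A$. We let $A$ act in standard form on $H\coloneqq \ell^2(\Gamma)$, where the block $M_{d_\pi}$ has multiplicity $d_\pi$.

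\begin{notation}
We use subscripts to say where the legs of a tensor are placed. The subscripts $a,b,c$ name copies of $A$. A subscript $H$ on a leg belonging to $A$ means that this leg acts on $H$, and likewise for a second copy $K$ of $H$. Two juxtaposed subscripts indicate that $\Delta$ has been applied. For instance, if $x\in A$, then $x_{aH}$ is $\Delta(x)$, with its first leg in the copy $a$ and its second leg acting on $H$. A subscript $\pi\in I$ selects the component in $M_{d_\pi}$.
\end{notation}

A \emph{representation} of $\Gamma$ on a Hilbert space $E$ is a unitary $Z\in B(E)\ot A$ such that $Z_{E,ab}=Z_{E,a}Z_{E,b}$. The left and right regular representations $L,R\in B(H)\ot A$ satisfy
\begin{equation}\label{regular}
L_{H,a}^*\,x_H\,L_{H,a}=x_{aH},\qquad R_{H,a}\,x_H\,R_{H,a}^*=x_{Ha}\qquad\text{and}\qquad L_{H,a}R_{H,b}=R_{H,b}L_{H,a},
\end{equation}
for all $x\in A$. Moreover there is a self-adjoint unitary $U\in B(H)$ such that
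$$
R=(U\ot1)L(U\ot1)\qquad\text{and}\qquad UAU=A'.
$$
All of this can be found in \cite{KV}: $L$ is the flip of the left multiplicative unitary, $R$ is the right multiplicative unitary and $U$ is the product of the two modular conjugations. We write $x_{\bar H}$ for $UxU$ acting on $H$. Conjugating \eqref{regular} by $U$ we get
\begin{equation}\label{regular'}
R_{H,a}^*\,x_{\bar H}\,R_{H,a}=x_{a\bar H}\qquad\text{and}\qquad L_{H,a}\,x_{\bar H}\,L_{H,a}^*=x_{\bar Ha}.
\end{equation}

We let $G$ denote the compact quantum group dual to $\Gamma$. The entries of the matrices $L_\pi$ generate the $C^*$-algebra $C(G)\subseteq B(H)$ and the von Neumann algebra $L^\infty(G)$. The comultiplication of $G$ is determined by $(\Delta_G\ot\ide)(L)=L_{13}L_{23}$.

\subsection{Amenability}

A \emph{window} is a central projection $P\in A$ whose support $\Supp P\subseteq I$ is finite and nonempty. Its rank on $H$ is $|P|\coloneqq\sum_{\pi\in\Supp P}d_\pi^2$. For $\rho\in I$ we define $\delta_\rho(P)\ge 0$ by
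\begin{equation}\label{delta}
d_\rho\,|P|\,\delta_\rho(P)^2=\|L_\rho P-PL_\rho\|_{\HS}^2=\|P_{\rho H}-P_H\|_{\HS}^2,
\end{equation}
where the norms are computed on $H\ot\CC^{d_\rho}$ and the second equality comes from \eqref{regular}. We also set $L^P\coloneqq PLP\in B(PH)\ot A$.

Recall that $\Gamma$ is \emph{amenable} if $A$ has an invariant state. For $F\subseteq I$, let $\partial_\rho F$ be the set of all $\pi\in I$ such that $\rho\ot\pi$ has an irreducible constituent $\sigma$ with exactly one of $\pi$ and $\sigma$ in~$F$.

\begin{theorem}\label{amenable}
If $\Gamma$ is amenable, then:
\begin{enumerate}
\item $C(G)$ is nuclear.
\item For each finite $S\subseteq I$ and each $\ep>0$ there is a finite set $F\subseteq I$ such that $\sum_{\pi\in\partial_\rho F}d_\pi^2<\ep\sum_{\pi\in F}d_\pi^2$ for all $\rho\in S$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (1) is in \cite{BT}. By \cite{T} the quantum group $G$ is coamenable, and by \cite{K} this is equivalent to item~(2). In \cite{K} the condition is written with $\pi\ot\rho$, and one passes to $\rho\ot\pi$ by taking conjugates.
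\end{proof}

\begin{definition}
Let $S\subseteq I$ be finite and let $\ep>0$. A window $P$ is \emph{$(S,\ep)$-good} if there is a representation $Z\in B(PH)\ot\cR\ot A$ such that
$$
\delta_\rho(P)<\ep\quad\text{and}\quad\|Z_\rho-L^P_\rho\|_2<\ep\qquad\text{for all $\rho\in S$.}
$$
\end{definition}

\begin{proposition}\label{good}
If $\Gamma$ is amenable, then $(S,\ep)$-good windows exist for all $S$ and $\ep$.
\end{proposition}

\begin{proof}
Let $P$ be a window with support $F$. The operator $P_{\rho H}-P_H$ is a contraction, and it vanishes on the blocks $\pi\notin\partial_\rho F$ of $H$. Hence $|P|\delta_\rho(P)^2\le\sum_{\pi\in\partial_\rho F}d_\pi^2$. By Theorem~\ref{amenable}(2) there are windows $P_n$ with $\delta_\rho(P_n)\to0$ for every $\rho$.

Identify each $B(P_nH)\ot\cR$ with $\cR$ and define $\phi_n\colon C(G)\to\cR$ by $\phi_n(c)\coloneqq P_ncP_n\ot1$. The operators $c$ such that $|P_n|^{-1/2}\|cP_n-P_nc\|_{\HS}\to0$ form a $C^*$-algebra, which contains $C(G)$ by \eqref{delta}. So the maps $\phi_n$ induce a unital $*$-homomorphism $C(G)\to\cR^\omega$. By Theorem~\ref{amenable}(1) we can apply Proposition~\ref{Connes} to it. The matrices $Z^n_\rho\coloneqq(\psi_n\ot\ide)(L_\rho)$ are the components of a representation, and $\lim_\omega\|Z^n_\rho-L^{P_n}_\rho\|_2=0$ for every $\rho$. Thus $P_n$ is $(S,\ep)$-good for a suitable $n$.
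\end{proof}

\section{Cocycle actions}\label{cocycles}

\subsection{Basic properties}

\begin{definition}
A \emph{cocycle action} of $\Gamma$ on a von Neumann algebra $N$ consists of an injective normal unital $*$-homomorphism $\alpha\colon N\to N\ot A$ and a unitary $u\in N\ot A\ot A$, such that
\begin{equation}\label{cocycle}
\alpha_a(\alpha_b(x))=u_{a,b}\,\alpha_{ab}(x)\,u_{a,b}^*\qquad\text{and}\qquad u_{a,b}\,u_{ab,c}=\alpha_a(u_{b,c})\,u_{a,bc},
\end{equation}
for all $x\in N$. Here and below the leg in $N$ is not displayed, and $\alpha$ is applied only to this leg.
\end{definition}

A \emph{cochain} on a Hilbert space $E$ is a contraction $w\in B(E)\ot N\ot A$. Its \emph{defect} is
$$
D(w)\coloneqq w_a\,\alpha_a(w_b)\,u_{a,b}-w_{ab}.
$$
A \emph{trivialization} is a unitary cochain with zero defect. The cocycle $u$ is a \emph{coboundary} if there is a trivialization on $E=\CC$.

For a contraction $y\in B(E,E')\ot N$ we define a cochain $y\act w$ on $E'$ by
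$$
(y\act w)_a\coloneqq y\,w_a\,\alpha_a(y)^*.
$$
Clearly $y'\act(y\act w)=(y'y)\act w$. If $y$ is unitary, then the first equality in \eqref{cocycle} gives
\begin{equation}\label{defect1}
D(y\act w)=y\,D(w)\,\alpha_{ab}(y)^*.
\end{equation}

The \emph{perturbation} of $(\alpha,u)$ by a unitary $g\in N\ot A$ is the cocycle action given by
$$
\alpha^g\coloneqq\Ad g\circ\alpha\qquad\text{and}\qquad u^g_{a,b}\coloneqq g_a\,\alpha_a(g_b)\,u_{a,b}\,g_{ab}^*.
$$
So $u$ is a coboundary if and only if some $u^g$ equals $1$. We mark with a superscript $g$ the objects associated with $(\alpha^g,u^g)$. Substituting the definitions we obtain
\begin{equation}\label{defect2}
D^g(wg^*)=D(w)\,g_{ab}^*\qquad\text{and}\qquad y\act^g(wg^*)=(y\act w)\,g^*.
\end{equation}

\begin{lemma}\label{splitting}
Assume that $N$ is of type $\II$ and let $m\ge1$. There are a decomposition $N=M_m\ot N_0$, a unitary $g\in N\ot A$ and a cocycle action $(\alpha_0,u_0)$ on $N_0$, such that $\alpha^g=\ide\ot\alpha_0$ and $u^g=1\ot u_0$.
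\end{lemma}

\begin{proof}
Choose matrix units $e_{ij}$ for a unital copy of $M_m$ in $N$, and let $N_0$ be its relative commutant. In the finite algebra $N\ot A$, both $\alpha(e_{11})$ and $e_{11}$ have center valued trace $1/m$. Take $h\in N\ot A$ with $h^*h=\alpha(e_{11})$ and $hh^*=e_{11}$, and set $g\coloneqq\sum_ie_{i1}h\,\alpha(e_{1i})$. Then $g$ is unitary and $\alpha^g(e_{ij})=e_{ij}$. Hence $\alpha^g(N_0)\subseteq N_0\ot A$. By the first equality in \eqref{cocycle}, $u^g$ commutes with the $e_{ij}$.
\end{proof}

\subsection{The regular trivialization}

Let $W$ be the unitary cochain on $H$ defined by
$$
W_a\coloneqq L_{H,a}\,u_{a,H}^*.
$$
We also regard $W$ as a cochain on the tensor product of $H$ with any other Hilbert space. Item~(1) below is the stabilization trick of \cite{Su,VV}, and item~(4) is Fell's absorption principle.

\begin{proposition}\label{W}
The cochain $W$ has the following properties:
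\begin{enumerate}
\item $W$ is a trivialization.
\item $\alpha_H(x)\act W=W$ for each unitary $x\in N$.
\item $W^g=(g_H\act W)\,g^*$ for each unitary $g\in N\ot A$.
\item $(Z_{E,\bar H}^*\act W)_a=Z_{E,a}W_a$ for each representation $Z$ on a Hilbert space $E$.
\item $(R_{H,K}^*\,u_{H,K}^*)\act W=W$ as cochains on $H\ot K$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)\enspace We have
$$
W_a\,\alpha_a(W_b)\,u_{a,b}=L_{H,a}L_{H,b}\,u_{a,bH}^*\,\alpha_a(u_{b,H})^*\,u_{a,b}=L_{H,ab}\,u_{ab,H}^*=W_{ab},
$$
where the first equality comes from \eqref{regular}; and the second one, from \eqref{cocycle}.

\smallskip

\noindent(2)\enspace By \eqref{cocycle} and \eqref{regular}, $W_a\,\alpha_a(\alpha_H(x))=L_{H,a}\,\alpha_{aH}(x)\,u_{a,H}^*=\alpha_H(x)\,W_a$.

\smallskip

\noindent(3)\enspace By \eqref{regular}, $W^g_a=L_{H,a}\,g_{aH}\,u_{a,H}^*\,\alpha_a(g_H)^*g_a^*=g_H\,W_a\,\alpha_a(g_H)^*g_a^*$.

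\smallskip

\noindent(4)\enspace By \eqref{regular'}, $L_{H,a}Z_{E,\bar H}L_{H,a}^*=Z_{E,\bar H}Z_{E,a}$. That is, $Z_{E,\bar H}^*L_{H,a}Z_{E,\bar H}=Z_{E,a}L_{H,a}$. Moreover $Z_{E,\bar H}$ commutes with $u_{a,H}$, because its second leg lies in $A'$.

\smallskip

\noindent(5)\enspace Set $y\coloneqq R_{H,K}^*u_{H,K}^*$. By \eqref{regular},
$$
yW_a=R_{H,K}^*L_{H,a}\,u_{aH,K}^*\,u_{a,H}^*\qquad\text{and}\qquad W_a\,\alpha_a(y)=L_{H,a}R_{H,K}^*\,u_{a,HK}^*\,\alpha_a(u_{H,K})^*.
$$
The right hand sides coincide by \eqref{cocycle} and the last equality in \eqref{regular}.
\end{proof}

\begin{proposition}\label{infinite}
If $N$ is properly infinite, then $u$ is a coboundary.
\end{proposition}

\begin{proof}
Since $H$ is separable, there is a unitary $y\in B(H,\CC)\ot N$. By \eqref{defect1} and Proposition~\ref{W}(1), the cochain $y\act W$ is a trivialization.
\end{proof}

\begin{proposition}\label{types}
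Let $z$ be the central projection of $N$ such that $Nz$ is properly infinite and $N(1-z)$ is finite. Then $\alpha(z)=z\ot1$.
\end{proposition}

\begin{proof}
The map $x\mapsto\alpha(x)(1-z)$ is a $*$-homomorphism from $Nz$ to the finite algebra $N(1-z)\ot A$. So it is zero, and $\alpha(z)\le z$.

Consider the map $\beta\coloneqq\Ad W\circ\alpha$ on $B(H)\ot N$. By Proposition~\ref{W}(1) we have $\beta_a\circ\beta_b=\beta_{ab}$. Since $\beta$ is injective, applying $\epsilon$ to the leg $b$ we get $(\ide\ot\epsilon)\circ\beta=\ide$. As $z$ commutes with $W$, the element $q\coloneqq z-\beta(z)$ is a projection, and $(\ide\ot\epsilon)(q)=0$. Moreover
$$
q_a=z-\beta_a(z)\le z-\beta_a(\beta_b(z))=q_{ab}.
$$
Now $q_{ab}$ annihilates every vector $\xi\ot t_\pi$, and hence so does $q_a$. Since $t_\pi$ has tensor rank $d_\pi$, this forces $q_\pi=0$. Thus $\beta(z)=z$, and so $\alpha(z)=z$.
\end{proof}

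\section{Comparison of compressions}\label{comparison}

In this section $(\alpha,u)$ is a cocycle action on a finite von Neumann algebra $N$. For a window $P$ we consider the cochain $W^P\coloneqq PWP$ on $PH$. Given cochains $w$ and $w'$ on spaces $E$ and $E'$ of the same finite dimension, and a finite set $S\subseteq I$, we put
$$
d_S(w,w')\coloneqq\inf_y\,\max_{\rho\in S}\|(y\act w)_\rho-w'_\rho\|_2,
$$
where $y$ runs over the unitaries of $B(E,E')\ot N$. This is a pseudometric. We write $k\cdot w$ for $w$ regarded as a cochain on $E\ot\CC^k$. Clearly $d_S(k\cdot w,k\cdot w')\le d_S(w,w')$.

\begin{theorem}\label{compare}
Let $P$ be an $(S,\ep)$-good window and let $Q$ be a window with $\delta_\pi(Q)<\ep$ for all $\pi\in\Supp P$. There is an integer $k\ge1$, independent of $N$, $\alpha$ and $u$, such that
$$
d_S\bigl(k|Q|\cdot W^P,\;k|P|\cdot W^Q\bigr)<7\ep.
$$
\end{theorem}

We will pass from one of these cochains to the other through the cochain $L^PW^Q$ on $QH\ot PK$, defined by $(L^PW^Q)_a\coloneqq L^P_{K,a}W^Q_a$.

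\begin{proposition}[Exchange of windows]\label{exchange}
Let $P$ and $Q$ be windows and let $\eta$ be the maximum of the numbers $\delta_\pi(Q)$ with $\pi\in\Supp P$. Then $d_S\bigl(|Q|\cdot W^P,\,L^PW^Q\bigr)\le4\eta$ for every~$S$.
\end{proposition}

\begin{proof}
Consider the unitaries
$$
\Theta_0\coloneqq R_{K,\bar H}^*\,R_{H,K}^*\in B(H\ot K)\qquad\text{and}\qquad\Theta\coloneqq\Theta_0\,u_{H,K}^*\in B(H\ot K)\ot N.
$$
By items (5) and (4) of Proposition~\ref{W}, we have $\Theta\act W=V$, where $V_a\coloneqq R_{K,a}W_a$.

Set $\bar P\coloneqq UPU$, which is again a window. The projections $e\coloneqq P_HQ_K$ and $f\coloneqq Q_H\bar P_K$ both have rank $r\coloneqq|P||Q|$. The compression $eWe$ is $|Q|\cdot W^P$. Since $R=(U\ot1)L(U\ot1)$, the unitary $U_K$ carries $fVf$ to $L^PW^Q$. So we must estimate $d_S(eWe,fVf)$.

For $x\in A$, equalities \eqref{regular} and \eqref{regular'} give
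$$
R_{K,\bar H}\,x_K\,R_{K,\bar H}^*=x_{K\bar H}=R_{H,K}^*\,x_{\bar H}\,R_{H,K}.
$$
Taking $x=\bar P$ we get $\Theta_0^*\bar P_K\Theta_0=P_H$. On the other hand $Q_H$ commutes with $R_{K,\bar H}$, and so $\Theta_0^*Q_H\Theta_0=Q_{HK}$. Therefore
$$
\Theta_0^*f\Theta_0=P_H\,Q_{HK}.
$$
This projection commutes with $e$, which is central in $A\ot A$. Thus $e'\coloneqq\Theta_0e\Theta_0^*$ and $f$ are commuting projections of rank $r$. By \eqref{delta}, the rank of $e'-f$ is
$$
\bigl\|P_H(Q_K-Q_{HK})\bigr\|_{\HS}^2=\sum_{\pi\in\Supp P}d_\pi^2\,|Q|\,\delta_\pi(Q)^2\le r\eta^2.
$$
Let $s\in B(H\ot K)$ be a unitary that interchanges the ranges of $e'(1-f)$ and $f(1-e')$, and is the identity on the orthogonal complement of their sum. Then $se's^*=f$ and $\|s-1\|_{\HS}\le2\eta\sqrt r$.

Since $e$ commutes with $u_{H,K}$, we have $s\Theta e=fs\Theta$. Call this element $y$. It is a unitary from the range of $e$ to the range of $f$, with coefficients in $N$, and
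$$
y\act(eWe)-fVf=fsVs^*f-fVf=f(s-1)Vs^*f+fV(s^*-1)f.
$$
By \eqref{HS}, every component of each of the last two terms has $2$-norm at most $2\eta$.
\end{proof}

\begin{proposition}\label{absorption}
Let $P$ be an $(S,\ep)$-good window and let $Q$ be any window. There is an integer $k\ge1$, independent of $N$, $\alpha$ and $u$, such that $d_S\bigl(k|P|\cdot W^Q,\;k\cdot L^PW^Q\bigr)<3\ep$.
\end{proposition}

\begin{proof}
Let $Z\in B(PK)\ot\cR\ot A$ be a representation with $\|Z_\rho-L^P_\rho\|_2<\ep$ for all $\rho\in S$. We view it on $E\coloneqq PK\ot L^2(\cR)$. The element $Y\coloneqq Z_{E,\bar H}Q_H$ is a unitary of the factor $B(PK)\ot\cR\ot B(QH)$. Compressing the equality in Proposition~\ref{W}(4) by $Q_H$, we obtain
$$
Y^*\,W^Q_\rho\,Y=Z_\rho W^Q_\rho\qquad\text{for all $\rho\in I$.}
$$
By the Kaplansky density theorem, there are a unital copy of some $M_k$ in $\cR$ and a unitary $y\in B(PK)\ot M_k\ot B(QH)$ with $\|y-Y\|_2<\ep$. These choices do not involve the cocycle action. For $\rho\in S$ we have
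$$
\|y^*W^Q_\rho y-L^P_\rho W^Q_\rho\|_2\le2\|y-Y\|_2+\|Z_\rho-L^P_\rho\|_2<3\ep.
$$
Since $y$ has no leg in $N$, we have $y^*W^Qy=y^*\act W^Q$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compare}]
Combine Propositions~\ref{exchange} and~\ref{absorption}.
\end{proof}

\begin{lemma}\label{almost}
For every window $P$ and all $\rho,\sigma\in I$,
$$
\|1-W^P_\rho(W^P_\rho)^*\|_2\le\delta_\rho(P)\qquad\text{and}\qquad\|D(W^P)_{\rho,\sigma}\|_2\le\delta_\rho(P).
$$
\end{lemma}

\begin{proof}
Since $W$ is a trivialization,
$$
1-W^P_a(W^P_a)^*=PW_a(1-P)W_a^*P\qquad\text{and}\qquad D(W^P)=-PW_a(1-P)\,\alpha_a(W_b)\,u_{a,b}\,P.
$$
Since $P$ commutes with $u_{a,H}$, we have $PW_a(1-P)=PL_{H,a}(1-P)\,u_{a,H}^*$. Both inequalities now follow from \eqref{HS} and \eqref{delta}.
\end{proof}

\section{Cocycles of amenable quantum groups are coboundaries}\label{vanishing}

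The cochains $W^P$ live on spaces of growing dimension. When $N$ is of type $\II$, the projections of $N$ allow us to bring all of them into $N\ot A$. Up to Proposition~\ref{step} inclusive, $(\alpha,u)$ is a cocycle action on a von Neumann algebra $N$ of type $\II$.

\begin{definition}
Let $P$ be a window. A \emph{$P$-model} is an element $v^*\act W\in N\ot A$, where $v\in B(\CC,H)\ot N$ satisfies
$$
v^*v=1\qquad\text{and}\qquad vv^*=P\,\alpha_H(p),
$$
for some projection $p\in N$ with center valued trace $1/|P|$.
\end{definition}

\begin{lemma}\label{models}
Let $P$ be a window.
\begin{enumerate}
\item If $w$ is a $P$-model, then the $P$-models are exactly the elements $x\act w$, where $x$ is a unitary of~$N$.
\item An element $w$ is a $P$-model for $(\alpha,u)$ if and only if $wg^*$ is a $P$-model for $(\alpha^g,u^g)$.
\item Assume that $N=M_m\ot N_0$, $\alpha=\ide\ot\alpha_0$ and $u=1\ot u_0$, with $m=l|P|$. Let $W_0$ be the regular trivialization of $(\alpha_0,u_0)$. Under any unitary identification of $PH\ot\CC^l$ with $\CC^m$, the cochain $l\cdot W_0^P$ is a $P$-model.
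\item $P$-models exist, and each $P$-model $w$ satisfies
$$
\|1-w_\rho w_\rho^*\|_2\le\delta_\rho(P)\qquad\text{and}\qquad\|D(w)_{\rho,\sigma}\|_2\le\delta_\rho(P)\qquad\text{for all $\rho,\sigma\in I$.}
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1)\enspace Suppose that $w$ is given by $v$ and $p$. Then $x\act w$ is given by $vx^*$ and $p$. Conversely, let $w'$ be given by $v'$ and $p'$. Choose a unitary $t\in N$ with $tpt^*=p'$ and set $v''\coloneqq\alpha_H(t)v$. By Proposition~\ref{W}(2), we have $(v'')^*\act W=w$. Since $v'$ and $v''$ have the same range projection, $x\coloneqq(v')^*v''$ is unitary and $w'=x\act w$.

\smallskip

\noindent(2)\enspace The isometry $v$ has range projection $P\alpha_H(p)$ if and only if $g_Hv$ has range projection $P\alpha^g_H(p)$. By Proposition~\ref{W}(3) and \eqref{defect2}, we have $(g_Hv)^*\act^gW^g=(v^*\act W)g^*$.

\smallskip

\noindent(3)\enspace Let $p\in M_m$ be a projection of rank $l$. Then $\alpha_H(p)=p$ and $W=1\ot W_0$. It suffices to take as $v$ an isometry from $\CC^m$ to $H\ot\CC^m$ with range $PH\ot p\CC^m$.

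\smallskip

\noindent(4)\enspace Apply Lemma~\ref{splitting} with $m=|P|$. By item~(3) and Lemma~\ref{almost}, the perturbed cocycle action has a $P$-model that satisfies both inequalities. By item~(2) and \eqref{defect2}, so does $(\alpha,u)$. By item~(1) and \eqref{defect1}, the inequalities hold for all $P$-models.
\end{proof}

\begin{proposition}\label{step}
Let $P$ and $Q$ be as in Theorem~\ref{compare}. For each $P$-model $w$ there is a $Q$-model $w'$ such that $\|w_\rho-w'_\rho\|_2<7\ep$ for all $\rho\in S$.
\end{proposition}

\begin{proof}
By Lemma~\ref{models}(1) it is enough to find one pair of models with this property. By Lemma~\ref{models}(2) we are free to perturb the cocycle action. Let $k$ be as in Theorem~\ref{compare} and set $m\coloneqq k|P||Q|$. By Lemma~\ref{splitting} we can assume that $N=M_m\ot N_0$, $\alpha=\ide\ot\alpha_0$ and $u=1\ot u_0$. By Lemma~\ref{models}(3), the cochains $k|Q|\cdot W_0^P$ and $k|P|\cdot W_0^Q$ are then a $P$-model $w''$ and a $Q$-model $w'$.

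Since $k$ does not depend on the cocycle action, Theorem~\ref{compare} applies to $(\alpha_0,u_0)$. It gives a unitary $x\in M_m\ot N_0=N$ such that $\|(x\act w'')_\rho-w'_\rho\|_2<7\ep$ for all $\rho\in S$. The pair $x\act w''$, $w'$ is as required.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be a countable amenable discrete quantum group and let $N$ be a von Neumann algebra with no finite type~I summand. For every cocycle action $(\alpha,u)$ of $\Gamma$ on $N$ there is a unitary $w\in N\ot\ell^\infty(\Gamma)$ such that
$$
(w\ot1)\,(\alpha\ot\ide)(w)\,u=(\ide\ot\Delta)(w).
$$
In particular $\Ad w\circ\alpha$ is an action of $\Gamma$ on $N$.
\end{theorem}

\begin{proof}
By Proposition~\ref{types}, the cocycle action is the direct sum of its restrictions to the properly infinite part and to the finite part of $N$. By Proposition~\ref{infinite} we can therefore assume that $N$ is of type $\II$.

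Using Proposition~\ref{good}, choose recursively finite sets $S_1\subseteq S_2\subseteq\cdots$ with union $I$ and windows $P_1,P_2,\dots$, such that $P_n$ is $(S_n,2^{-n})$-good and $\Supp P_n\subseteq S_{n+1}$. By Lemma~\ref{models}(4) and Proposition~\ref{step}, there are $P_n$-models $w^n$ with
$$
\|w^n_\rho-w^{n+1}_\rho\|_2<7\cdot2^{-n}\qquad\text{for all $\rho\in S_n$.}
$$
Hence the contractions $w^n$ converge in the $\sigma$-strong$^*$ topology to some $w\in N\ot A$. On bounded sets, the product and the maps $\alpha$ and $\Delta$ are continuous for this topology. Since $\delta_\rho(P_n)\to0$ for every $\rho$, Lemma~\ref{models}(4) yields $ww^*=1$ and $D(w)=0$. Finally $w$ is unitary, because $N\ot A$ is finite.
\end{proof}

\begin{remark}\label{sharp}
The conclusion fails for every $N$ that has a finite type~I summand. Take $\Gamma=\mathbb Z^2$, the trivial map $\alpha$ and the scalar cocycle $u((i,j),(k,l))=e^{2\pi\sqrt{-1}\,\vartheta jk}$, with $\vartheta$ irrational. A trivialization would provide two unitaries of $N$ with multiplicative commutator $e^{2\pi\sqrt{-1}\,\vartheta}$. But there is a unital $*$-homomorphism from $N$ to some $M_m$, and taking determinants we would get $m\vartheta\in\mathbb Z$.
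\end{remark}

\begin{remark}
For an arbitrary $N$, Theorem~\ref{main} applies to $\cR\ot N$. So, for amenable $\Gamma$, the factor $B(H)$ can be replaced by $\cR$ in the stabilization trick. For $N=\CC$ this says that every unitary $2$-cocycle on $\Gamma$ is the cocycle of a projective representation with values in $\cR$, whether or not $\Gamma$ is of Kac type.
\end{remark}

\section{Cleft extensions are crossed products with trivial cocycle}\label{cleft}

In this section $\Gamma$ is amenable, $\theta\colon M\to M\ot L^\infty(G)$ is an action of the dual compact quantum group $G$ on a von Neumann algebra $M$, and $N$ is its fixed point algebra. In particular $G$ can be any second countable compact group.

\begin{definition}
A \emph{cleaving unitary} is a unitary $X\in M\ot A$ such that $(\theta\ot\ide)(X)=X_{13}L_{23}$. The extension $N\subseteq M$ is \emph{cleft} if it has a cleaving unitary.
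\end{definition}

By \cite[Proposition~1.22]{VV}, which is written there with the opposite side conventions, a cleaving unitary $X$ defines a cocycle action on $N$ by
\begin{equation}\label{from X}
\alpha_a(x)\coloneqq X_a\,x\,X_a^*\qquad\text{and}\qquad u_{a,b}\coloneqq X_aX_bX_{ab}^*,
\end{equation}
and $(M,\theta)$ is isomorphic to the corresponding cocycle crossed product, endowed with its dual action. One says that $\theta$ is a \emph{dual action} if it is isomorphic to the dual action on the crossed product by an action of $\Gamma$, that is, with $u=1$.

\begin{theorem}\label{cleft is dual}
If $N$ has no finite type~I summand and $N\subseteq M$ is cleft, then there is a cleaving unitary which is a representation of $\Gamma$. Consequently $\theta$ is a dual action.
\end{theorem}

\begin{proof}
Let $X$ be a cleaving unitary and let $w$ be the trivialization of \eqref{from X} given by Theorem~\ref{main}. Then $Y\coloneqq wX$ is a cleaving unitary, and
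$$
Y_aY_b=w_a\,\alpha_a(w_b)\,X_aX_b=w_a\,\alpha_a(w_b)\,u_{a,b}\,X_{ab}=w_{ab}X_{ab}=Y_{ab}.
$$
So the cocycle defined by $Y$ equals $1$.
\end{proof}

The next proposition is an instance of Connes' $2\times2$ matrix trick (compare with \cite[Section~7.2]{MT}).

\begin{proposition}\label{is cleft}
If $M$ is finite and $M\rtimes_\theta G$ is a factor, then $N$ is a factor and $N\subseteq M$ is cleft.
\end{proposition}

\begin{proof}
The fixed point algebra of an action of $G$ is a corner of the crossed product. So $N$ is a factor. Fix $\pi\in I$ and let $V\coloneqq\operatorname{diag}(1,L_\pi)\in L^\infty(G)\ot M_{2d_\pi}$. The algebra
$$
B\coloneqq\{x\in M\ot M_{2d_\pi}:(\theta\ot\ide)(x)=V_{23}^*\,x_{13}\,V_{23}\}
$$
is the fixed point algebra of a perturbation of $\theta\ot\ide$ by a $1$-cocycle. Such a perturbation does not change the crossed product $(M\rtimes_\theta G)\ot M_{2d_\pi}$, and so $B$ is a finite factor. The projections $\operatorname{diag}(1,0)$ and $\operatorname{diag}(0,1)$ belong to $B$ and are equivalent in $M\ot M_{2d_\pi}$. Hence they have the same trace, and they are equivalent in $B$. A partial isometry of $B$ from the second one to the first one has as its only nonzero block a unitary $X_\pi\in M\ot M_{d_\pi}$, which satisfies $(\theta\ot\ide)(X_\pi)=(X_\pi)_{13}(L_\pi)_{23}$. The family $(X_\pi)_{\pi\in I}$ is a cleaving unitary.
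\end{proof}

Recall that $\theta$ is \emph{minimal} if it is faithful and $N'\cap M=\CC$.

\begin{corollary}
If $M$ is finite, $M\rtimes_\theta G$ is a factor and $N$ is infinite dimensional, then $\theta$ is a dual action. In particular, every minimal action of $G$ on a $\II$ factor is a dual action.
\end{corollary}

\begin{proof}
By Proposition~\ref{is cleft}, $N$ is a $\II$ factor and $N\subseteq M$ is cleft. So Theorem~\ref{cleft is dual} applies. If $\theta$ is minimal, then $M\rtimes_\theta G$ is a factor by \cite{V}. If moreover $M$ is a $\II$ factor, then $N$ is infinite dimensional, since $N'\cap M=\CC$.
\end{proof}

\end{document}
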